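\documentclass[12pt]{article}
\usepackage{times,amssymb,amsmath}

\begin{document}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\A}{{\mathcal A}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\bD}{{\mathbf D}}
\newcommand{\tD}{\tilde{\mathbf D}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eop}{\hfill\rule{3mm}{3mm}\medskip}
\renewcommand{\thefootnote}{}

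\title{Meyer's inequalities on Riemannian path spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\footnote{key words: path space, Riesz transform, Meyer's inequalities,
Ornstein-Uhlenbeck operator, Lie brackets, Malliavin calculus.}
\begin{abstract}
The Riesz transform of the Ornstein-Uhlenbeck operator on the path space of
any compact Riemannian manifold is shown to be bounded on $L^p$ for all
$1<p<\infty$. This gives Meyer's equivalence of first order Sobolev norms, and
an $L^p$ Hodge decomposition for $H$-vector fields. The proof uses two-vector
fields whose divergences are the singular parts of the Lie brackets of
$H$-vector fields.
\end{abstract}

Fix a closed connected Riemannian manifold $M$ of dimension $d$ and an
orthonormal frame $u_0$ at a point $x_0$. Give the space $C_{x_0}M$ of
continuous paths $x:[0,1]\to M$ from $x_0$ the Brownian motion measure $\mu$,
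with expectation $\E$. Write $U_t$ for the horizontal lift of $x$ from $u_0$,
$B_t$ for its anti-development, and $H=L^2([0,1];\R^d)$. A smooth cylindrical
function $F=\hat F(x_{s_1},\dots,x_{s_k})$ has an $H$-valued gradient and
damped gradient, \cite{Dri92}, \cite{FM93}:
$$(\bD F)_s=\sum_{j:\,s_j>s}U_{s_j}^{-1}\nabla_j\hat F,\qquad
\tD F=(\cM^*)^{-1}\bD F,$$
where $(\cM h)_s=h_s+\frac12\Ric_{U_s}\int_0^sh_r\,dr$. Their norms are
pointwise comparable. By the integration by parts formula of Bismut and Driver,
\begin{equation}\label{ibp}
\E\langle\tD F,h\rangle=\E\,F\int_0^1\langle h_s,dB_s\rangle,\qquad h\in H,
\end{equation}
they are closable in $L^p$, $1<p<\infty$. The closures have a common domain
$\D^{1,p}$. We let $\A$ denote either the Ornstein-Uhlenbeck operator
$\bD^*\bD$ of Driver and R\"ockner \cite{DR92} or its damped version
$\tD^*\tD$. Thus $\A$ is the non-negative self-adjoint operator of the form
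$\E\langle{\bf a}\tD F,\tD F\rangle$ on $\D^{1,2}$, with ${\bf a}=\cM\cM^*$ or
${\bf a}=I$.

\medskip\noindent{\bf Theorem A.} {\it For every $1<p<\infty$ the operator
$(1+\A)^{-1/2}$ is an isomorphism of $L^p(\mu)$ onto $\D^{1,p}$. In particular
there is $C=C(M,p)$ such that for $F\in\D^{1,p}$
\begin{equation}\label{meyer}
C^{-1}\|(1+\A)^{1/2}F\|_p\le\|F\|_p+\|\bD F\|_p\le C\|(1+\A)^{1/2}F\|_p .
\end{equation}}

On flat Wiener space (\ref{meyer}) is Meyer's theorem \cite{Mey84}, see also
\cite{Pis88}, on which the Sobolev theory of Malliavin calculus is built. Path
groups with a flat invariant connection reduce to that case, \cite{FF97}. Bakry
\cite{Bak87} treated diffusions with Ricci curvature bounded below. Shigekawa
\cite{Shi02} allowed an exponentially integrable lower bound, given a
logarithmic Sobolev inequality, with a loss in the exponent. Recently the
obstacle method of Ouyang, Spector and Stockdale \cite{OSS26} has given the
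right hand inequality for $p\le2$ with no curvature assumption, \cite{CJLL26},
\cite{MWZ26}. We use their argument for that range. For $p>2$ there is no such
general principle: uniform bounds fail even among stratified Lie groups
\cite{MWZ26}, and the theorem of \cite{CDLY26} assumes a gradient estimate for
the heat semigroup. The new content of (\ref{meyer}) is the right hand
inequality for $p>2$ and the left hand one for $p<2$. We know of no non-flat
$M$ for which these were available.

The difficulty is that the bracket of two $H$-vector fields is in general not
an $H$-vector field, \cite{CM96}, \cite{Dri99}. It contains an infinitesimal
rotation of $B$. Commuting $\bD$ with $\A$ therefore produces a term of top
order, where the results above have a curvature term of order zero. Our
starting point is the idea of Elworthy and Li \cite{EL03} of choosing vector
fields with calculable brackets, so that Shigekawa's formula \cite{Shi86} gives
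the divergence of their exterior products explicitly. Applied to a suitable
family it shows that these rotations are divergences of two-vector fields. On
path space such an identity is in \cite{EL08}, and related Weitzenb\"ock
formulae are in \cite{CF97}, \cite{CF01}. What we add is that, on gradients,
the top order term is then triangular in the time parameter of the path. A
weight which increases with time makes it as small as we please. There remains
an unbounded term, which is critical for the logarithmic Sobolev inequality and
is not small. We deal with it by a differential inequality in the exponent $p$.

In \S1 we set up finite dimensional spaces of broken geodesics, in the spirit
of \cite{AD99} and \cite{CZ03}, on which the identities we need are exact. The
brackets and the commutator are studied in \S2. In \S3 we bound the Riesz
transform uniformly in the dimension, and in \S4 we pass to the limit. We do
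not treat derivatives of higher order, loop spaces, or the growth of $C$ in $p$.

\section{Broken geodesics and a Markovian connection}

Throughout $|\cdot|$ is the Euclidean or Hilbert-Schmidt norm. Take $n=Nm$ and
divide the {\it levels} $1,\dots,n$ into $N$ consecutive {\it blocks}
$I_1,\dots,I_N$ of length $m$. In \S1 and \S2 constants $C$ depend only on $M$,
and constants $C_N$ only on $M$ and $N$.

Let $E=(\R^d)^n$, with points $b=(b_1,\dots,b_n)$, projections $P_ib=b_i$ and
standard Gaussian measure $\gamma=\gamma_n$. Integrals with no measure shown
are with respect to $\gamma$. Each standard basis vector $e_\alpha$ has a level
$\ell(\alpha)$, and we write $\alpha\in I_k$ if $\ell(\alpha)\in I_k$. Let
$\cS^j$ be the $C^j$ functions whose derivatives of order at most $j$ have
polynomial growth, and $\cS=\cap_j\cS^j$.

Fix a smooth $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,2d]$ and to $0$ on
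$[3d,\infty)$. For $i\in I_k$ set
$$S_i=\frac1m\sum_{l\in I_k,\;l\le i}|b_l|^2,\qquad\theta_i=\chi(S_i),\qquad
\xi_i=n^{-1/2}\theta_ib_i .$$
Call $i$ {\it active} if $S_i<3d$. Otherwise $\theta_i$ vanishes with all its
derivatives. The active levels form an initial segment of each block, so
\begin{equation}\label{active}
\sum_{i\in I_k\ {\rm active}}(1+|b_i|)^2\le Cm,\qquad\sum_{i=1}^n|\xi_i|^2\le3d .
\end{equation}
Define $u_i:E\to O(M)$ by parallel translation of $u_{i-1}$ along the geodesic
$\exp(s\,u_{i-1}\xi_i)$, $0\le s\le1$. Let $v_i$ and $q_i$ be the pull backs by
$u_i$ of the canonical form and the Levi-Civita connection form. They take
values in $\R^d$ and $\mathfrak{so}(d)$, and $v_0=0$, $q_0=0$. With $R_u$ the
curvature tensor read in the frame $u$,
\begin{equation}\label{structure}
dv_i=-q_i\wedge v_i,\qquad(dq_i+q_i\wedge q_i)(X,Y)=R_{u_i}(v_iX,v_iY).
\end{equation}

Put $q={\rm diag}(q_0,\dots,q_{n-1})$. Then $\nabla=d+q$ is a metric connection
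on the trivial bundle over $E$ with fibre $E$. Its curvature is
$$\Omega(X,Y)={\rm diag}\big(R_{u_{i-1}}(v_{i-1}X,v_{i-1}Y)\big)_{1\le i\le n}.$$
The forms $\omega_i=db_i+q_{i-1}b_i$ make up a coframe, since $q_{i-1}$
involves only $b_1,\dots,b_{i-1}$. {\it From now on tangent vectors are
identified with elements of $E$ by means of $\omega$.} So $v_j$ and $q_j$
become linear maps on $E$, and $e_\alpha$ becomes the vector field
\begin{equation}\label{Dalpha}
D_\alpha=\frac\partial{\partial b_\alpha}
-\sum_{j>\ell(\alpha)}\Big\langle q_{j-1}(e_\alpha)b_j,
\frac\partial{\partial b_j}\Big\rangle .
\end{equation}
Write $Df=\sum_\alpha(D_\alpha f)e_\alpha$ and $D_Xf=\langle Df,X\rangle$. On
vector or matrix valued functions $D$ acts componentwise. By induction on $j$
we have the following {\it adaptedness}: if $f$ depends only on
$b_1,\dots,b_j$, then $D_\alpha f$, $v_je_\alpha$ and $q_j(e_\alpha)$ depend
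only on $b_1,\dots,b_j$, and all three vanish when $\ell(\alpha)>j$.

\begin{lemma}\label{lem-lsi}
The adjoint of $D$ is given, for vector fields $X$ of class $\cS^1$, by
$$\delta X=\langle b,X\rangle-\sum_\alpha D_\alpha X_\alpha
=\langle b,X\rangle-\tr\nabla X .$$
For $f\in\cS$ we have $\Ent(f^2)\le2\int|Df|^2$, where
$\Ent(h)=\int h\log(h/\int h)$.
\end{lemma}

{\it Proof.} The $j$-th term of the sum in (\ref{Dalpha}) is an infinitesimal
rotation of $b_j$ with coefficient independent of $b_j$. It integrates to zero
in $b_j$, which gives the first expression for $\delta$. The second follows
since $q_{\ell(\alpha)-1}(e_\alpha)=0$. If $\E_i$ denotes integration in
$b_{i+1},\dots,b_n$, the same remark gives
$\partial_\alpha\E_i(f^2)=2\E_i(fD_\alpha f)$ for $\ell(\alpha)=i$. Hence
$|\partial_{b_i}(\E_if^2)^{1/2}|^2\le\E_i|P_iDf|^2$. Now $\Ent(f^2)$ is the sum
over $i$ of the mean entropies of $\E_if^2$ in the variable $b_i$. Apply
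Gross's inequality \cite{Gro75} to each. \eop

\begin{lemma}\label{lem-bounds}
Let $\kappa_l=\max_j\sum_{\ell(\alpha)=l}|v_je_\alpha|^2$ and
$V=1+\max_j|q_j|$. Then
$$\sum_{l\in I_k}\kappa_l\le\frac CN,\qquad\int e^{V^2/C}\le C,\qquad
\max_j|Dv_j|\le C_NV .$$
In particular $|v_j|\le C$.
\end{lemma}

{\it Proof.} Set
$z_i=d\xi_i+q_{i-1}\xi_i=n^{-1/2}(\theta_iP_i+b_i\otimes D\theta_i)$. Along the
$i$-th geodesic the structure equations read $v'=d\xi_i+q\xi_i$ and
$q'=R(\xi_i,v)$. So $v$ solves Jacobi's equation with $v(0)=v_{i-1}$,
$v'(0)=z_i$, and
\begin{equation}\label{jacobi}
\begin{split}
v_i&=J_iv_{i-1}+K_iz_i,\\
q_i&=q_{i-1}+R_{u_{i-1}}(\xi_i,v_{i-1}\,\cdot\,)
+O\big(|\xi_i|^2|v_{i-1}|+|\xi_i||z_i|\big).
\end{split}
\end{equation}
Here $J_i$ and $K_i$ are fixed smooth matrix functions of $(u_{i-1},\xi_i)$, with
\begin{equation}\label{JK}
J_i=I-\tfrac12R_{u_{i-1}}(\,\cdot\,,\xi_i)\xi_i+O(|\xi_i|^3),\qquad
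K_i=I+O(|\xi_i|^2).
\end{equation}
By (\ref{active}) all the products $J_j\cdots J_{i+1}$ are bounded by $C$.

From (\ref{Dalpha}), $P_lD\theta_i=2m^{-1}\chi'(S_i)b_l$ if $l\le i$ lies in
the block of $i$, and $P_lD\theta_i=0$ otherwise. So by (\ref{active}), for
$\ell(\alpha)=l$,
$$\max_j|v_je_\alpha|\le C\sum_i|z_ie_\alpha|
\le Cn^{-1/2}(1+|b_l|)\,{\bf 1}_{\{l\ {\rm active}\}} .$$
Squaring and summing over a block gives the first estimate.

Next $|D\theta_i|\le Cm^{-1/2}$, and $|b_i|\le Cm^{1/2}$ for active $i$, so
$|z_i|\le Cn^{-1/2}$. The remainders in (\ref{jacobi}) therefore have bounded
sum, and $V\le C+\max_j|Q_j|$ for
$Q_j=\sum_{i\le j}R_{u_{i-1}}(\xi_i,v_{i-1}\,\cdot\,)$. The $i$-th increment of
$Q$ is odd in $b_i$, and $\sum_i|Q_i-Q_{i-1}|^2\le C$. In any Euclidean space
$\cosh|x+y|+\cosh|x-y|\le2\cosh|x|\cosh|y|$, by convexity of $\cosh\sqrt t$.
Hence
$$\cosh(\lambda|Q_j|)\exp\Big(-\frac{\lambda^2}2\sum_{i\le j}|Q_i-Q_{i-1}|^2\Big)$$
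is a supermartingale for each $\lambda$. This gives
$\gamma(\max_j|Q_j|>s)\le2e^{-s^2/C}$ and the second estimate.

Finally $|Db_i|\le\sqrt d+V|b_i|$, whence $|DD\theta_i|\le CVm^{-1/2}$ and
$$\sum_i|Dz_i|\le CV(nm)^{-1/2}\sum_{i\ {\rm active}}(1+|b_i|)\le CN^{1/2}V .$$
Since $|Du_i|\le CV$ and $|D\xi_i|\le|z_i|+V|\xi_i|$, (\ref{JK}) gives
$|DJ_i|+|DK_i|\le CV(|\xi_i|^2+1/n)$. Differentiating the first line of
(\ref{jacobi}) and summing proves the third estimate. \eop

Define $(\cM_nX)_i=X_i+\frac1{2n}\Ric_{u_{i-1}}\sum_{l<i}X_l$. Put
$a=\cM_n\cM_n^*$ or $a=I$, according to the choice of $\A$. Gronwall's lemma
bounds $\cM_n^{-1}$, and $|D\cM_n|\le CV$. So
\begin{equation}\label{a}
C^{-1}\le a\le C,\qquad\sum_\beta|(D_\beta a)X|^2\le CV^2|X|^2 .
\end{equation}
Our approximation to $\A$ is $Af=\delta(aDf)$.

\section{Two-vector fields and the commutator}

{\bf 2.1 \hskip5pt The Lie brackets.} Since $\omega=\nabla b$ we have
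$\nabla_Xb=X$, and the torsion of $\nabla$ is $\Omega b$:
\begin{equation}\label{bracket}
[X,Y]=\nabla_XY-\nabla_YX-\Omega(X,Y)b .
\end{equation}
The last term is the singular one, since $|b|$ is of order $\sqrt n$.

Call $r={\rm diag}(r_1,\dots,r_n)$ a {\it predictable rotation} if each $r_i$
is an $\mathfrak{so}(d)$-valued function of $b_1,\dots,b_{i-1}$ of class $\cS$.
Examples are $\Omega_{\beta\alpha}=\Omega(e_\beta,e_\alpha)$. If $r$ is a
predictable rotation, so is
$$\RR r=\frac12\sum_\eta\Omega(e_\eta,re_\eta).$$
Moreover $(\RR r)_i$ involves only the $r_l$ with $l<i$. Thus $\RR$ is
nilpotent and we can define predictable rotations
$$G_{\beta\alpha}=(1+\RR)^{-1}\Omega_{\beta\alpha}.$$

\begin{proposition}\label{prop-rot}
For $f\in\cS^2$,
\begin{equation}\label{rot}
\langle Df,\Omega_{\beta\alpha}b\rangle=-\delta(G_{\beta\alpha}Df).
\end{equation}
The $i$-th entry $G_{\beta\alpha,i}$ vanishes unless
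$i>\max(\ell(\alpha),\ell(\beta))$, and for all $i$ and $k$
\begin{equation}\label{G}
\sum_{\beta\in I_k}\sum_\alpha|G_{\beta\alpha,i}|^2\le\frac CN,\qquad
\sum_{\beta,\alpha}|DG_{\beta\alpha,i}|^2\le C_NV^2 .
\end{equation}
\end{proposition}

{\it Proof.} From $\delta(hX)=h\,\delta X-D_Xh$ we get
$$\delta\big((D_Yf)X-(D_Xf)Y\big)
=\big\langle Df,\;(\delta X)Y-(\delta Y)X-[X,Y]\big\rangle .$$
Up to sign, the vector field on the right is the divergence of $X\wedge Y$. We
apply this to $\sum_\eta e_\eta\wedge re_\eta$, for $r$ a predictable rotation.
The fields $e_\eta$ and $re_\eta$ lie in one level, so by adaptedness
$\nabla_{e_\eta}(re_\eta)=\nabla_{re_\eta}e_\eta=0$ and
$$[e_\eta,re_\eta]=-\Omega(e_\eta,re_\eta)b,\qquad\delta e_\eta=b_\eta,\qquad
\delta(re_\eta)=\langle b,re_\eta\rangle .$$
Summing over $\eta$ gives $-2\delta(rDf)=2\langle Df,(r+\RR r)b\rangle$. For
$r=G_{\beta\alpha}$ this is (\ref{rot}).

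Omitting the subscript $\beta\alpha$, the definition of $G$ reads
\begin{equation}\label{volterra}
G_i=\Omega_i-\frac12\sum_{l<i}\ \sum_{\ell(\eta)=l}
R_{u_{i-1}}(v_{i-1}e_\eta,v_{i-1}G_le_\eta).
\end{equation}
Hence $|G_i|\le|\Omega_i|+C\sum_{l<i}\kappa_l|G_l|$, where
$|\Omega_i|\le C|v_{i-1}e_\beta||v_{i-1}e_\alpha|$. The vanishing statement
follows by induction. Taking the $\ell^2$ norm over $\beta\in I_k$ and all
$\alpha$, Lemma \ref{lem-bounds} and Gronwall's lemma give the first bound in
(\ref{G}). Now apply $D$ to (\ref{volterra}) and take the $\ell^2$ norm over
all $\beta$ and $\alpha$. By the first bound and the Cauchy-Schwarz inequality
in $\eta$, the terms in which $D$ does not fall on $G_l$ contribute at most
$C(V+|Dv_{i-1}|)\le C_NV$. Gronwall's lemma gives the second bound. \eop

Write $\nabla_\beta$ for $\nabla_{e_\beta}$.

\begin{proposition}\label{prop-W}
For vector fields $X$, $Y$ of class $\cS^2$,
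\begin{equation}\label{W}
\int\delta X\,\delta Y=\int\langle X,Y\rangle
+\sum_{\beta,\eta}\int\langle\Xi_\beta,e_\eta\rangle\langle\nabla_\eta Y,e_\beta\rangle,
\end{equation}
where $\Xi_\beta=\nabla_\beta X-\sum_\alpha G_{\beta\alpha}DX_\alpha$. Consequently
\begin{equation}\label{delta}
\int(\delta X)^2\le C\int\big(|DX|^2+V^2|X|^2\big).
\end{equation}
\end{proposition}

{\it Proof.} Let $\nabla^2_{Y,Z}=\nabla_Y\nabla_Z-\nabla_{\nabla_YZ}$. By Lemma
\ref{lem-lsi} and $\nabla_Yb=Y$,
$$D_Y\delta X-\delta(\nabla_YX)=\langle X,Y\rangle+\tr(\nabla X\,\nabla Y)
-\sum_\alpha\big\langle(\nabla^2_{Y,e_\alpha}-\nabla^2_{e_\alpha,Y})X,e_\alpha\big\rangle .$$
By (\ref{bracket}),
$\nabla^2_{Y,e_\alpha}-\nabla^2_{e_\alpha,Y}
=\Omega(Y,e_\alpha)-\nabla_{\Omega(Y,e_\alpha)b}$. The entries of
$\Omega(Y,e_\alpha)$ vanish at levels up to $\ell(\alpha)$. Therefore
$\langle\Omega(Y,e_\alpha)X,e_\alpha\rangle=0$ and, by adaptedness and
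(\ref{rot}),
$$\langle\nabla_{\Omega(Y,e_\alpha)b}X,e_\alpha\rangle
=\langle DX_\alpha,\Omega(Y,e_\alpha)b\rangle
=-\sum_\beta Y_\beta\,\delta(G_{\beta\alpha}DX_\alpha).$$
Integration gives
$$\int\delta X\,\delta Y=\int\Big(\langle X,Y\rangle+\tr(\nabla X\,\nabla Y)
-\sum_{\alpha,\beta}\langle G_{\beta\alpha}DX_\alpha,DY_\beta\rangle\Big).$$
The last sum involves $D_\eta Y_\beta$ only for $\ell(\eta)>\ell(\beta)$, and
then $D_\eta Y_\beta=\langle\nabla_\eta Y,e_\beta\rangle$. This proves (\ref{W}).

Put $I_{\ge k}=I_k\cup\dots\cup I_N$. The Cauchy-Schwarz inequality in $\alpha$,
at each level, and (\ref{G}) give
\begin{equation}\label{GDX}
\sum_{\beta\in I_k}\Big|\sum_\alpha G_{\beta\alpha}DX_\alpha\Big|^2
\le\frac CN\sum_{\eta\in I_{\ge k}}|D_\eta X|^2 .
\end{equation}
Summing over $k$ and using $|\nabla X-DX|\le V|X|$ we obtain (\ref{delta}). \eop

\noindent{\bf 2.2 \hskip5pt A weight in time.} Let $w$ be the diagonal matrix
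with $w_\beta=2^k$ for $\beta\in I_k$, and put $D^wf=w^{1/2}Df$. The operator
$A$ acts componentwise on vectors. The next estimate is the main step.

\begin{proposition}\label{prop-comm}
Let $f\in\cS$, $\psi=D^wf$ and $\rho\in\cS^2$. Then
$$\Big|\int\rho^2\langle D^wAf-A\psi,\psi\rangle\Big|
\le\frac C{\sqrt N}\int\big(\rho^2|D\psi|^2+|D\rho|^2|\psi|^2\big)
+C_N\int V^2\rho^2|\psi|^2 .$$
\end{proposition}

{\it Proof.} Call the two integrals on the right $\cD$ and $\cV$. Put
$\phi=Df$ and
$$\cD_k=\sum_{\eta\in I_{\ge k}}\int\big(\rho^2|D\phi_\eta|^2+|D\rho|^2\phi_\eta^2\big).$$
These decrease in $k$, and $\sum_k2^k\cD_k\le2\cD$.

Let $Z_\beta=D_\beta\phi-D\phi_\beta$. By (\ref{bracket}) and (\ref{rot}) its
components are
$$[D_\beta,D_\alpha]f=\langle\phi,q(e_\beta)e_\alpha-q(e_\alpha)e_\beta\rangle
+\delta(G_{\beta\alpha}\phi).$$
The squares of the first terms sum to at most $4V^2|\phi|^2$. For the second
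terms write
$\rho\,\delta(G_{\beta\alpha}\phi)
=\delta(\rho G_{\beta\alpha}\phi)+\langle D\rho,G_{\beta\alpha}\phi\rangle$
and apply (\ref{delta}) and (\ref{G}). When $\beta\in I_k$ the matrix
$G_{\beta\alpha}$ sees only the components of $\phi$ in $I_{\ge k}$. So
\begin{equation}\label{Z}
\sum_{\beta\in I_k}\int\rho^2|Z_\beta|^2\le\frac CN\cD_k+C_N\cV .
\end{equation}

Take $X=a\phi$, so that $\delta X=Af$ and
$D_\eta X=aD\phi_\eta+aZ_\eta+(D_\eta a)\phi$. By (\ref{a}), and (\ref{Z})
summed over the blocks $k,\dots,N$,
\begin{equation}\label{DX}
\sum_{\eta\in I_{\ge k}}\int\rho^2|D_\eta X|^2\le C\cD_k+C_N\cV .
\end{equation}
In Proposition \ref{prop-W} we have $\Xi_\beta=aD\phi_\beta+\cE_\beta$, with
$$\cE_\beta=aZ_\beta-\sum_\alpha G_{\beta\alpha}DX_\alpha
+(D_\beta a)\phi+q(e_\beta)a\phi .$$
By (\ref{a}), (\ref{GDX}), (\ref{Z}) and (\ref{DX}), the estimate (\ref{Z})
holds with $\cE_\beta$ in place of $Z_\beta$. Multiplying by $2^k$ and summing,
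\begin{equation}\label{err}
\sum_\beta w_\beta\int\rho^2|\cE_\beta|^2\le\frac CN\cD+C_N\cV .
\end{equation}

Now use (\ref{W}) with $Y=\rho^2w\phi$. Its left hand side is
$\int\rho^2\langle D^wAf,\psi\rangle$. Since $w$ commutes with $q$,
$$\langle\nabla_\eta Y,e_\beta\rangle
=w_\beta D_\eta(\rho^2\phi_\beta)+w_\beta\rho^2(q(e_\eta)\phi)_\beta .$$
Also $\sum_\beta w_\beta\int\langle aD\phi_\beta,D(\rho^2\phi_\beta)\rangle
=\int\rho^2\langle A\psi,\psi\rangle$. By (\ref{err}) the remaining terms of
(\ref{W}) are bounded by
$$C_N\cV+C\Big(\frac\cD N+C_N\cV\Big)^{1/2}\cD^{1/2}
+C(\cD+C_N\cV)^{1/2}\cV^{1/2}\le\frac C{\sqrt N}\cD+C_N\cV .$$
\eop

\section{Uniform bounds for the Riesz transform}

We keep the name $A$ for the self-adjoint operator of the closure of the form
$\int\Gamma(f)$ on $C_c^\infty(E)$, where $\Gamma(f)=\langle aDf,Df\rangle$.
For vector valued functions $\Gamma$ is summed over the components. Put $L=1+A$
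and $\Lambda=L^{1/2}$.

\begin{theorem}\label{thm-uniform}
For each $p\ge6$ there are $N$ and $C$, depending only on $M$ and $p$, such
that for all $n=Nm$
$$\|D\Lambda^{-1}g\|_r\le C\|g\|_r,\qquad2\le r\le p .$$
\end{theorem}

The case $r=2$ follows from (\ref{a}), so by interpolation it is enough to take
$r=p$ and $g\in C_c^\infty$.

\medskip\noindent{\bf 3.1 \hskip5pt Preliminaries.} The semigroup $e^{-sA}$ is
symmetric and Markovian. We use three standard facts, whose constants do not
depend on $n$.
\begin{enumerate}
\item[(S1)] $\|Le^{-sL}\|_{p\to p}\le C_p/s$, by \cite{Ste70}. Since
$\Lambda=\pi^{-1/2}\int_0^\infty\tau^{-1/2}Le^{-\tau L}d\tau$, also
$\|\Lambda e^{-sL}\|_{p\to p}\le C_ps^{-1/2}$.
\item[(S2)] $\|e^{-sA}\|_{p\to p+cs}\le1$ for some $c=c(M)>0$, by Lemma
\ref{lem-lsi} and \cite{Gro75}.
\item[(S3)] By subordination $\|(t\Lambda)^je^{-t\Lambda}\|_{r\to r}\le C_j$
for $1\le r\le\infty$. Interpolating between $r=\infty$ and the spectral
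theorem gives
$\int_0^\infty\|t\Lambda e^{-t\Lambda}g\|_p^p\,dt/t\le C_p\|g\|_p^p$.
\end{enumerate}
Let $\cC$ be the space of $f\in\cap_j{\rm Dom}(A^j)$ with $A^jf$ bounded for
all $j\ge0$. It contains $C_c^\infty$ and is preserved by $\Lambda^{\pm1}$,
$e^{-sL}$, $e^{-t\Lambda}$ and $(\lambda+L)^{-1}$, $\lambda\ge0$. For fixed $n$
the frame (\ref{Dalpha}) and its inverse have coefficients in $\cS$. So the
coefficients of $A$, their derivatives and the inverse of its ellipticity
constant grow polynomially. Interior elliptic estimates on unit balls then
give, for each multi-index $\nu$, some $c=c(M,n,\nu)$ with
$$|\partial^\nu f(b)|\le c(1+|b|)^c\sum_{j\le c}\|A^jf\|_\infty .$$
Thus $\cC\subset\cS$. For $g\in\cC$ the maps $t\mapsto e^{-tL}g$ and
$t\mapsto e^{-t\Lambda}g$ are smooth on $[0,\infty)$, and decay exponentially,
in each seminorm $\|A^j\cdot\|_\infty$. This justifies the differentiations and
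integrations by parts below, and shows that all quantities we absorb are finite.

Let $p\le r\le p+1$ and $f,h\in\cS$. Put $\psi=D^wf$ and $\Phi=(h,\psi)$, with
values in $\R\times E$. The function $\rho=|\Phi|^{(r-2)/2}$ is in $\cS^2$ and
$|D\rho||\psi|\le p\rho|D\Phi|$. By Proposition \ref{prop-comm} we can, and do,
fix $N=N(M,p)$ so large that
\begin{equation}\label{K}
\Big|\int|\Phi|^{r-2}\langle D^wLf-L\psi,\psi\rangle\Big|
\le\frac12\int|\Phi|^{r-2}\Gamma(\Phi)+C\int V^2|\Phi|^r .
\end{equation}
Here and from now on $C$ may depend on $p$, and so on $N$, but not on $n$. By
the chain rule
\begin{equation}\label{chain}
\int|\Phi|^{r-2}\langle L\Phi,\Phi\rangle\ge\int|\Phi|^{r-2}\Gamma(\Phi).
\end{equation}
Write $\cJ_r=\int|\psi|^{r-2}\Gamma(\psi)$ and $\cV_r=\int V^2|\psi|^r$. For
$\rho=|\psi|^{(r-2)/2}$ and $Y=w^{1/2}\psi$ we have
$\delta(\rho^2Y)=\rho\,\delta(\rho Y)-\rho\langle D\rho,Y\rangle$. So
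(\ref{delta}) gives
\begin{equation}\label{dual}
\Big|\int|\psi|^{r-2}\langle D^wh,\psi\rangle\Big|
\le C\Big(\int|\psi|^{r-2}h^2\Big)^{1/2}(\cJ_r+\cV_r)^{1/2}.
\end{equation}
Combine (\ref{K}) and (\ref{chain}) for $\Phi=(0,\psi)$ with (\ref{dual}) for
$h=Lf$. The result is
\begin{equation}\label{J}
\cJ_r\le C\int|\psi|^{r-2}(Lf)^2+C\cV_r .
\end{equation}

\medskip\noindent{\bf 3.2 \hskip5pt The unbounded term.} For $f\in\cC$ set
$Tf=V^{2/p}(\Lambda f,D^wf)$, and let $\sigma=\frac12+\frac1p<1$.

\begin{lemma}\label{lem-T}
For $f\in\cC$ and $s>0$,
$\ \|Tf\|_p\le C\big(s^{-\sigma}\|f\|_p+s^{1-\sigma}\|Lf\|_p\big)$.
\end{lemma}

{\it Proof.} We first show that for $0<\epsilon\le\frac12$
\begin{equation}\label{eps}
\|D^wf\|_{p+\epsilon}\le C\epsilon^{-1/2}
\big(\|f\|_{p+2\epsilon}+\epsilon\|Lf\|_{p+2\epsilon}\big).
\end{equation}
We may assume that the bracket equals $1$ and that $\psi=D^wf\ne0$. Let
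$y(r)=\|\psi\|_r$, for $p\le r\le p+2\epsilon$. Then
$\Ent(|\psi|^r)=r^2y^{r-1}y'$. The entropy inequality and Lemma
\ref{lem-bounds} give
$$\cV_r\le C\big(\Ent(|\psi|^r)+y^r\big)\le Cy^r(1+y'/y).$$
By (\ref{dual}) with $h=f$, (\ref{J}) and H\"older's inequality,
$$y^{2r}\le Cy^{r-2}\big(\epsilon^{-2}y^{r-2}+y^r+y^{r-1}y'\big).$$
In terms of the positive non-increasing function $z=y^{-2}$ this says
$$1\le C(\epsilon^{-2}z^2+z-z').$$
Average over $p+\epsilon\le r\le p+2\epsilon$. With $z_0=z(p+\epsilon)$ we get
$1\le C(z_0^2/\epsilon^2+z_0/\epsilon)$. So $z_0\ge\epsilon/C$, which is
(\ref{eps}).

By Lemma \ref{lem-bounds}, $\|V^2\|_k\le Ck$ for $k\ge1$. H\"older's inequality
therefore gives $\|V^{2/p}h\|_p\le C\epsilon^{-1/p}\|h\|_{p+\epsilon}$. Take
$\epsilon=c'\min(s,1)$, with $c'\le\frac12$ so small that $e^{-sA/2}$ is a
contraction from $L^p$ to $L^{p+2\epsilon}$, by (S2). Then (\ref{eps}) and (S1)
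show that
$$\|Te^{-sL}f\|_p\le Ce^{-s/2}\epsilon^{-\sigma}\|f\|_p\le Cs^{-\sigma}\|f\|_p .$$
The lemma follows from $f=e^{-sL}f+\int_0^se^{-\tau L}Lf\,d\tau$. \eop

Fix $g\in C_c^\infty$ and put $g_t=e^{-t\Lambda}g$, $f_t=\Lambda^{-1}g_t$ and
$\psi_t=D^wf_t$.

\begin{lemma}\label{lem-V}
$\displaystyle\int_0^\infty t\int V^2\big(g_t^2+|\psi_t|^2\big)^{p/2}d\gamma\,dt
\le C\|g\|_p^p$.
\end{lemma}

{\it Proof.} The left hand side is
$\int_0^\infty(t^{2/p}\|Tf_t\|_p)^p\,dt/t$. By Lemma \ref{lem-T} with
$s=\tau^2$, and (S3),
$\|T\Lambda g_\tau\|_p\le C\tau^{-1-2/p}\|\Lambda g_{\tau/2}\|_p$. Since
$f_t=\int_t^\infty(\tau-t)\Lambda g_\tau\,d\tau$,
$$t^{2/p}\|Tf_t\|_p\le C\int_t^\infty\Big(\frac t\tau\Big)^{2/p}
\|\tau\Lambda g_{\tau/2}\|_p\,\frac{d\tau}\tau .$$
Apply Young's inequality on the multiplicative group $(0,\infty)$, and then
(S3). \eop

\noindent{\bf 3.3 \hskip5pt Proof of Theorem \ref{thm-uniform}.} We follow the
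pattern of P.~Stein's proof of the conjugate function theorem \cite{Ste33}.
With dots for derivatives in $t$,
$$\ddot g_t=Lg_t,\qquad\dot\psi_t=-D^wg_t,\qquad\ddot\psi_t=D^wLf_t,\qquad
Lf_t=-\dot g_t .$$
We twice use the identity $\Theta(0)=\int_0^\infty t\,\ddot\Theta(t)\,dt$, to
compare $\|\psi_0\|_p^p$ with
$$\cG=\int_0^\infty t\int|\psi_t|^{p-2}\big(\dot g_t^2+\Gamma(g_t)\big)d\gamma\,dt .$$

First let $\Theta(t)=\frac1p\int|\psi_t|^p$. By (\ref{dual}) and (\ref{J}),
\begin{eqnarray*}
\ddot\Theta&\le&(p-1)\int|\psi_t|^{p-2}|\dot\psi_t|^2
+\int|\psi_t|^{p-2}\langle D^wLf_t,\psi_t\rangle\\
&\le&C\int|\psi_t|^{p-2}\big(\dot g_t^2+\Gamma(g_t)\big)+C\int V^2|\psi_t|^p .
\end{eqnarray*}
So by Lemma \ref{lem-V}
\begin{equation}\label{upper}
\|\psi_0\|_p^p\le C\cG+C\|g\|_p^p .
\end{equation}
Next take $\lambda\ge1$, $\Phi_t=(\lambda g_t,\psi_t)$ and
$\Theta(t)=\frac1p\int|\Phi_t|^p$. We have
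$\ddot\Phi_t=L\Phi_t+(0,D^wLf_t-L\psi_t)$. By (\ref{K}) and (\ref{chain}),
$$\ddot\Theta\ge\int|\Phi_t|^{p-2}\Big(|\dot\Phi_t|^2+\frac12\Gamma(\Phi_t)\Big)
-C\int V^2|\Phi_t|^p .$$
Keep only the derivatives of the first component, and use $|\Phi_t|\ge|\psi_t|$
and Lemma \ref{lem-V}. With $C$ independent of $\lambda$ this gives
\begin{equation}\label{lower}
\lambda^2\cG\le C\|\psi_0\|_p^p+C\lambda^p\|g\|_p^p .
\end{equation}
For $\lambda$ large enough (\ref{upper}) and (\ref{lower}) give
$\|\psi_0\|_p\le C\|g\|_p$. Since $|D\Lambda^{-1}g|\le|\psi_0|$ the theorem is
proved. \eop

\section{From broken geodesics to path space}

{\bf 4.1 \hskip5pt Comparison of measures and gradients.} Fix $p\ge2$ and take
the $N$ given by Theorem \ref{thm-uniform} for the exponent $3p$. Let
$n\to\infty$ through the factorials, and put $t_i=i/n$. Let Cyl be the smooth
cylindrical functions with rational times. Since $F$ and $\bD F$ depend
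continuously in $L^p$ on the times, Cyl is dense in every $\D^{1,p}$. We embed
$E$ isometrically in $H$, sending $X$ to the step function equal to
$\sqrt nX_i$ on $(t_{i-1},t_i]$.

For almost every path the points $x_{t_i}$ are joined by unique minimal
geodesics. Translating $u_0$ along these gives frames $\hat u_i$. Define
$\pi_n:C_{x_0}M\to E$ by
$b_i=\sqrt n\,\hat u_{i-1}^{-1}\exp_{x_{t_{i-1}}}^{-1}(x_{t_i})$, and set
$$\cO_n=\{b:\ |b_i|<n^{1/8}\hbox{ and }S_i<2d\hbox{ for all }i\}.$$
On $\cO_n$ every $\theta_i$ equals $1$, so $u_i\circ\pi_n=\hat u_i$ on
$\pi_n^{-1}\cO_n$. For large $n$ the base points of $u_1,\dots,u_n$ map $\cO_n$
diffeomorphically onto an open subset of $M^n$. Hence $f\circ\pi_n\in{\rm Cyl}$
for $f\in C_c^\infty(\cO_n)$. Take a smooth $\chi_1$ with values in $[0,1]$,
equal to $1$ on $[0,\frac23]$ and to $0$ on $[\frac34,\infty)$, and put
$$\zeta_n=\prod_{i=1}^n\chi_1(n^{-1/8}|b_i|)\prod_{k=1}^N\chi_1(S_{km}/2d)
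\in C_c^\infty(\cO_n).$$
On functions of $|b_1|,\dots,|b_n|$ the operator $D$ is the Euclidean gradient.
So Gaussian tail bounds and the law of large numbers give
\begin{equation}\label{zeta}
\|1-\zeta_n\|_r+\|D\zeta_n\|_r\to0\quad\hbox{for all }r<\infty .
\end{equation}

\begin{lemma}\label{lem-meas}
(a) On $\cO_n$ the law of $\pi_n$ has a density $\varrho_n\le C$ with respect
to $\gamma_n$, and $\|{\bf 1}_{\cO_n}\varrho_n-1\|_2\to0$. In particular its
total variation distance from $\gamma_n$ tends to zero.

(b) The orthogonal matrices $\tau_i=\hat u_i^{-1}U_{t_i}$ satisfy
$\|\tau_i-\tau_{i-1}\|_{L^r(\mu)}\le C_r/n$ for $r<\infty$, and
$\max_i|\tau_i-I|\to0$ in probability.
\end{lemma}

{\it Proof.} (a) Let $j(\xi)=1-\frac16\Ric(\xi,\xi)+O(|\xi|^3)$ be the Jacobian
of $\exp_x$. Uniformly for $x\in M$, $t\le1$ and $|\xi|$ at most half the
injectivity radius, the heat kernel of $\frac12\Delta$ satisfies
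$$p_t(x,\exp_x\xi)=(2\pi t)^{-d/2}e^{-|\xi|^2/2t}
\Big(j(\xi)^{-1/2}+\frac t{12}\tr\,\Ric_x+O(t|\xi|+t^2)\Big).$$
This is the classical expansion, in the uniform form of Theorem 1.1 of
\cite{Lud}. Thus on $\cO_n$
$$\log\varrho_n=\frac1{12n}\sum_i\big(\tr\,\Ric_{u_{i-1}}
-\langle\Ric_{u_{i-1}}b_i,b_i\rangle\big)+O(n^{-1/8}).$$
The first term is bounded on $\cO_n$. Under $\gamma_n$ it is a sum of
martingale differences, with variance $O(1/n)$. Since $\gamma_n(\cO_n)\to1$,
(a) follows.

(b) Use normal coordinates $y$ about $x_{t_{i-1}}$ and the frame obtained by
radial translation of $\hat u_{i-1}$. Its connection form is
$\varpi=\frac12R(y,dy)+O(|y|^2)$, so both $\varpi$ and its divergence are
$O(|y|)$. The probability that the path leaves a fixed normal ball before $t_i$
is $O(n^{-k})$ for all $k$. Until it does, the matrix $\tau$ of $U_t$ in this
frame solves $d\tau=-\varpi(\circ dx)\tau$. In It\^o form both coefficients of
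this equation are $O(|y|)$, and $|y|$ is $O(n^{-1/2})$ in each $L^r$. This
gives the first claim, and shows that $\tau_i-\tau_{i-1}$ has conditional mean
$O(n^{-3/2})$ given the path up to $t_{i-1}$. The second claim follows by
Doob's inequality. \eop

For $F\in{\rm Cyl}$ and large $n$, let $F_n\in\cS$ be obtained by evaluating
$F$ at the base points of the frames $u_i$. Then $F_n\circ\pi_n=F$ on
$\pi_n^{-1}\cO_n$, and $DF_n$ is bounded uniformly in $n$ since $|v_j|\le C$.

\begin{lemma}\label{lem-grad}
(a) For $f\in C_c^\infty(\cO_n)$,
$\ \|\bD(f\circ\pi_n)\|_{L^p(\mu)}\le C\|Df\|_{L^{3p}(\gamma_n)}$.

(b) For $F\in{\rm Cyl}$, $({\bf 1}_{\cO_n}DF_n)\circ\pi_n\to\tD F$ and
$({\bf 1}_{\cO_n}aDF_n)\circ\pi_n\to{\bf a}\tD F$ in $L^2(\mu;H)$.
\end{lemma}

{\it Proof.} (a) Regard $f$ as a function on $M^n$. Put
$Y_i=\sum_{j\ge i}u_j^{-1}\nabla_jf$ and $\|Y\|^2=\frac1n\sum_i|Y_i|^2$. Then
$D_Xf=\sum_i\langle Y_i,v_iX-v_{i-1}X\rangle$. On $\cO_n$ we have
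$z_i=n^{-1/2}P_i$, and $K_i$ is close to $I$. Given $h\in E$, by (\ref{jacobi})
the equations $v_iX-v_{i-1}X=n^{-1/2}h_i$ are solved by
$X_i=K_i^{-1}\big(h_i-(J_i-I)\sum_{l<i}h_l\big)$. By (\ref{JK}) and duality,
$$\|Y\|\le C\Big(1+\frac1n\sum_i|b_i|^4\Big)^{1/2}|Df| .$$
On the other hand summation by parts gives, for $t_{i-1}<s<t_i$,
$$\bD(f\circ\pi_n)_s=\tau_i^*Y_i+\sum_{j>i}(\tau_j-\tau_{j-1})^*Y_j .$$
So $|\bD(f\circ\pi_n)|\le C(1+n\sum_j|\tau_j-\tau_{j-1}|^2)^{1/2}\|Y\|$. Both
random factors are bounded in every $L^r$, uniformly in $n$. H\"older's
inequality and $\varrho_n\le C$ give (a).

(b) Put $W^n_j=J_j\cdots J_1$. On $\cO_n$,
$v_jX=n^{-1/2}\sum_{i\le j}W^n_j(W^n_i)^{-1}K_iX_i$, and
$$J_i-I=-\frac1{2n}R_{u_{i-1}}(\,\cdot\,,b_i)b_i+O(n^{-9/8}).$$
Under $\gamma_n$ the conditional mean of $R_{u_{i-1}}(\,\cdot\,,b_i)b_i$ is
$\Ric_{u_{i-1}}$. By Doob's inequality and Lemma \ref{lem-meas},
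$\sum_{i\le nt}(J_i-I)\circ\pi_n\to-\frac12\int_0^t\Ric_{U_s}ds$ uniformly in
$t$, in $\mu$-probability. Also $\sum_i|J_i-I|\le C$. Summation by parts and
Gronwall's lemma show that $W^n_{[nt]}\circ\pi_n$ converges in the same sense
to the solution of $\dot W_t=-\frac12\Ric_{U_t}W_t$, $W_0=I$. Since
$$(\tD F)_s=\sum_{j:\,s_j>s}(W_{s_j}W_s^{-1})^*U_{s_j}^{-1}\nabla_j\hat F,$$
the first claim follows by bounded convergence. So does the second, because by
Lemma \ref{lem-meas} the kernel of $(\cM_n-I)\circ\pi_n$ converges to that of
$\cM-I$ in $L^2([0,1]^2)$, in probability. \eop

For $f_n\in\cS$ write $f_n\leadsto f$ if $(\zeta_nf_n)\circ\pi_n\to f$ weakly in
$L^2(\mu)$.

\begin{lemma}\label{lem-weak}
Suppose $\sup_n(\|f_n\|_\infty+\|Df_n\|_{3p})<\infty$ and $f_n\leadsto f$. Then
$f\in\D^{1,p}$, and $(\zeta_nDf_n)\circ\pi_n\to\tD f$ weakly in $L^p(\mu;H)$.
\end{lemma}

{\it Proof.} By Lemma \ref{lem-grad}(a) and (\ref{zeta}) the functions
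$(\zeta_nf_n)\circ\pi_n$ are bounded in the reflexive space $\D^{1,p}$, so
$f\in\D^{1,p}$. Let $F\in{\rm Cyl}$ and let $h\in H$ be a step function with
rational jump times. For large $n$ it is a constant vector field on $E$, with
$\delta h=\langle b,h\rangle$. By (\ref{zeta}),
\begin{equation}\label{ibpn}
\int\zeta_nF_n\langle Df_n,h\rangle
=\int\zeta_nf_n\big(F_n\langle b,h\rangle-\langle DF_n,h\rangle\big)+o(1).
\end{equation}
The integrands are supported in $\cO_n$ and bounded in $L^2$. By Lemma
\ref{lem-meas}(a) we may therefore replace $\gamma_n$ by the law of $\pi_n$.

First use (\ref{ibpn}) with $1$ in place of $f_n$. By Lemma \ref{lem-grad}(b)
and (\ref{ibp}), $({\bf 1}_{\cO_n}\langle b,h\rangle)\circ\pi_n$ converges
weakly in $L^2$ to $\int_0^1\langle h,dB\rangle$. The norms converge to $|h|$,
so the convergence is strong. For the given $f_n$ the right hand side of
(\ref{ibpn}) therefore tends to
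$$\E f\Big(F\int_0^1\langle h,dB\rangle-\langle\tD F,h\rangle\Big)
=\E F\langle\tD f,h\rangle .$$
The products $Fh$ span a dense subspace of the dual of $L^p(\mu;H)$, and
$(\zeta_nDf_n)\circ\pi_n$ is bounded in $L^p(\mu;H)$. The result follows. \eop

\noindent{\bf 4.2 \hskip5pt Proof of Theorem A.} Write $L_n$, $\Lambda_n$ for
the operators of \S3, and now let $\Lambda=(1+\A)^{1/2}$. We first show that
$\Lambda^{-1}$ is bounded from $L^p$ to $\D^{1,p}$.

\medskip
{\it The case $p\ge2$.} Let $F\in{\rm Cyl}$ and $g_n=\zeta_nF_n$. For
$\lambda\ge0$ put $f_n=(\lambda+L_n)^{-1}g_n\in\cC$. Then
$$\|f_n\|_\infty\le\frac{\|F\|_\infty}{1+\lambda},\qquad
\|\Lambda_nf_n\|_\infty\le\|L_nf_n\|_\infty\le2\|F\|_\infty .$$
By Theorem \ref{thm-uniform}, Lemma \ref{lem-weak} applies along any
subsequence with $f_n\leadsto f$. For $F'\in{\rm Cyl}$,
$$(1+\lambda)\int\zeta_nf_nF'_n+\int\langle Df_n,aD(\zeta_nF'_n)\rangle
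=\int\zeta_n^2F_nF'_n .$$
By (\ref{zeta}) and the three lemmas above, in the limit
$$(1+\lambda)\E fF'+\E\langle\tD f,{\bf a}\tD F'\rangle=\E FF' .$$
Since $f\in\D^{1,2}$ this means $f=(\lambda+1+\A)^{-1}F$, and so the whole
sequence converges. From
$\Lambda_n^{-1}=\frac1\pi\int_0^\infty\lambda^{-1/2}(\lambda+L_n)^{-1}d\lambda$
and dominated convergence, $\Lambda_n^{-1}g_n\leadsto\Lambda^{-1}F$. Apply
Lemma \ref{lem-weak} and Theorem \ref{thm-uniform} again. We get
$\Lambda^{-1}F\in\D^{1,p}$ and
$$\|\tD\Lambda^{-1}F\|_p\le C\liminf_n\|D\Lambda_n^{-1}g_n\|_p
\le C\lim_n\|g_n\|_p=C\|F\|_p .$$
As Cyl is dense in $L^p$ and $\Lambda^{-1}$ is a contraction of $L^p$, the claim
follows.

\medskip
{\it The case $p<2$.} This argument is that of \cite{OSS26}, \cite{CJLL26} and
\cite{MWZ26}, with a positivity step as in \cite{BHV26}. We include it for
completeness. For $F\in L^2$ and $\lambda>0$ let $f$ minimise
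$\frac12\|\Lambda^{1/2}f\|_2^2+\lambda\|f\|_1-\E Ff$. Since $\|\cdot\|_1$ is
convex and continuous on $L^2$, the sum rule for subdifferentials gives
$f\in{\rm Dom}(\Lambda)=\D^{1,2}$ and $F=\Lambda f+h$, where $|h|\le\lambda$ and
$hf=\lambda|f|$. As $e^{-t\Lambda}$ contracts $L^1$ we have
$\E h(f-e^{-t\Lambda}f)\ge0$, and so $\E h\Lambda f\ge0$. Hence
$$\lambda^2\mu(f\ne0)\le\|h\|_2^2\le\E hF\le\lambda\|F\|_1 .$$
By the chain rule $\bD f=0$ almost everywhere on $\{f=0\}$, and there
$\bD\Lambda^{-1}F=\bD\Lambda^{-1}h$. Thus
$$\mu(|\bD\Lambda^{-1}F|>\lambda)\le\mu(f\ne0)+C\lambda^{-2}\|h\|_2^2
\le C\|F\|_1/\lambda .$$
Marcinkiewicz's theorem and $\D^{1,2}\subset\D^{1,p}$ give the claim.

\medskip
{\it The reverse inequality.} For $F\in{\rm Cyl}$ and bounded $F'$,
$$\E F'\Lambda F=\E F\Lambda^{-1}F'+\E\langle{\bf a}\tD F,\tD\Lambda^{-1}F'\rangle
\le C(\|F\|_p+\|\bD F\|_p)\|F'\|_{p/(p-1)} .$$
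So $\Lambda$ extends to a bounded map $\D^{1,p}\to L^p$, and
$\Lambda^{-1}\Lambda F=F$ on $\D^{1,p}$. Since $\Lambda^{-1}$ is injective on
$L^p$, its square being a resolvent, the theorem is proved. \eop

\noindent{\bf 4.3 \hskip5pt Hodge decomposition and gradient bounds.} Part (b)
below extends to $L^p$ the splitting off of exact forms in the $L^2$ theory of
\cite{EL00}, \cite{EL08}. For the damped operator read $\tD$ in place of $\bD$.

\begin{corollary}
Let $1<p<\infty$. There are $C,c>0$, depending only on $M$ and $p$, such that:

(a) $C^{-1}\|\A^{1/2}F\|_p\le\|\bD F\|_p\le C\|\A^{1/2}F\|_p$ for $F\in\D^{1,p}$.

(b) Every $X\in L^p(\mu;H)$ splits uniquely as $\bD F+X_0$, with $F\in\D^{1,p}$
and $\E\langle X_0,\bD F'\rangle=0$ for all $F'\in{\rm Cyl}$. Moreover
$\|\bD F\|_p\le C\|X\|_p$.

(c) $\|\bD e^{-t\A}F\|_p\le Ce^{-ct}\min(\|\bD F\|_p,\;t^{-1/2}\|F\|_p)$ for
$t>0$ and $F\in\D^{1,p}$.
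\end{corollary}

{\it Proof.} The operator $\A$ has a spectral gap above the constants,
\cite{Fan94}. By interpolation $e^{-t\A}$ decays exponentially on the functions
of mean zero in $L^p$, so $\A^{-1/2}$ is bounded on them. Let it vanish on
constants. The operator
$\Lambda-\A^{1/2}=(4\pi)^{-1/2}\int_0^\infty(1-e^{-t})t^{-3/2}e^{-t\A}dt$ is
also bounded on $L^p$. By Theorem A, ${\bf R}=\bD\A^{-1/2}$ is therefore
bounded for every $p$, and so is ${\bf R}^*$. Since $\bD F={\bf R}\A^{1/2}F$ and
$\A^{1/2}F={\bf R}^*\bD F$, we have (a). By density of Cyl the condition on
$X_0$ in (b) is equivalent to ${\bf R}^*X_0=0$. So (b) holds with
$F=\A^{-1/2}{\bf R}^*X$, and necessarily $\bD F={\bf R}{\bf R}^*X$. Part (c)
follows from (a), the exponential decay and the analyticity of $e^{-t\A}$. \eop

\subsubsection*{Special cases}
\begin{enumerate}
\item[(1)] Paths on $[0,T]$ are covered. Dividing the metric of $M$ by $T$ and
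rescaling time to $[0,1]$ preserves both the measure and the norm of the
gradient.
\item[(2)] For a flat torus $q$, $\Omega$ and $G$ vanish, and $A$ is the
Ornstein-Uhlenbeck operator of $\R^{nd}$. Theorem \ref{thm-uniform} is then
Meyer's dimension free inequality for exponents at least $2$.
\end{enumerate}

\end{document}
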